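\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{cond}[theorem]{Condition}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\av}[1]{[\![#1]\!]}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\bc}{\bar\chi}
\newcommand{\cM}{\mathcal M}
\newcommand{\bb}{\boldsymbol\beta}
\newcommand{\bd}{\boldsymbol\delta}
\newcommand{\bg}{\boldsymbol\gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\sm}{\setminus}

\begin{document}

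\title{Ising critical behavior of quenched\\ spatial scale-free random graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the critical exponents $\bb$, $\bd$ and $\bg$ of the quenched ferromagnetic Ising model on spatial scale-free random graphs, including continuum scale-free percolation and the $\mathbb S^1$ form of the hyperbolic random graph. The degrees have power-law exponent $\tau>3$, and edge probabilities decay as the distance to the power $-d(1+s)$. Our results hold in every dimension $d$, for all sufficiently small $s>0$.

On locally tree-like graphs with $\tau\in(3,5)$, both the quenched and the annealed model have $\bb=1/(\tau-3)$ and $\bd=\tau-2$. We prove that this universality does not survive an arbitrarily weak geometry. The exponents $\bb$ and $\bd=1+1/\bb$ vary continuously with $s$ and are given by an explicit quadratic equation, while $\bg=1$. The mean-field values are taken exactly when $\tau\ge 5-12s^2/(2-s)$. The cause is that each hub is screened by the spins around it, over a distance that is itself set by the critical exponents.
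\end{abstract}

\section{Introduction}

Which features of a network decide the universality class of a spin system living on it? For the Ising model, the standard answer is the tail of the degree distribution. If the degrees follow a power law with exponent $\tau$, the predicted exponents \cite{DGM,LVVZ} are those of the Curie-Weiss model for $\tau>5$, and
\begin{equation}\label{tree}
\bb=\frac1{\tau-3},\qquad \bd=\tau-2,\qquad \bg=1\qquad\text{for }\tau\in(3,5).
\end{equation}
Building on \cite{DM}, Dommers, Giardin\`a and van der Hofstad \cite{DGH} proved this for the quenched model on locally tree-like graphs. With Giberti and Prioriello \cite{DGGHP}, they found the same exponents for the annealed generalized random graph, although its critical temperature is different. On Erd\H{o}s-R\'enyi and random regular graphs, even the law of the critical magnetization is now known \cite{PS}.

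These results concern mean-field or locally tree-like models. Real networks are scale free, but they also contain many short cycles. The usual models with both properties place the vertices in a metric space: hyperbolic random graphs \cite{SKB,KPKVB}, scale-free percolation \cite{DHH,DW} and geometric inhomogeneous random graphs \cite{BKL}. The Ising model on these graphs is a finite-dimensional system with quenched, heavy-tailed disorder. It has no tree recursion, no explicit critical point and no reflection positivity, and to our knowledge none of its critical exponents has been determined. For non-spatial networks with triangles, see the simulations in \cite{Her}, and \cite{Cir} for percolation.

In this paper we compute $\bb$, $\bd$ and $\bg$ for spatial scale-free graphs whose edge probabilities decay slowly enough. The answer is not \eqref{tree}. On a tree, a hub influences the system in proportion to its degree. In space, most of its edges end in a region that the hub has already magnetized, and are wasted. What counts is an effective {\em charge}, which grows as a smaller power of the degree. The charges determine the critical equation of state, and the equation of state determines the charges. We prove both relations and solve them.

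\section{Model definitions and results}

\subsection{Spatial generalized random graph}

Fix $d\ge1$, $\tau>3$, $\nu>1$ and $s>0$ such that
\[
T:=\frac{\tau-1}{1+s}>2 .
\]
Let $\mathbb P(W>w)=w^{-T}$ for $w\ge1$, and put $t_0=\nu/\E[W^2]$ and $\lambda=st_0/(1+s)$. On the $d$-dimensional torus of volume $N$, let $|x|$ be the distance from $x$ to the origin, and let $\vol(x)$ be the volume of a Euclidean ball of radius $|x|$.

\begin{cond}[Connection function]\label{cond}
The function $\varphi\colon[0,\infty)\to[0,1)$ is continuously differentiable, with $\varphi(0)=0$ and $(1-\varphi)^2\le\varphi'\le1-\varphi$. In particular, $u/(1+u)\le\varphi(u)\le1-{\rm e}^{-u}$.
\end{cond}

\begin{definition}[Spatial generalized random graph]
The vertices form a Poisson process of intensity one on the torus and carry independent copies $W_x$ of $W$. Given these, the edges $xy$ are present independently with probability
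\[
p_{xy}=\varphi\big(\lambda W_xW_y\vol(x-y)^{-1-s}\big).
\]
\end{definition}

The choice $\varphi(u)=1-{\rm e}^{-u}$ is continuum scale-free percolation \cite{DHH,DW}. The choice $\varphi(u)=u/(1+u)$ with $d=1$ is the $\mathbb S^1$ model of \cite{SKB}, which is the asymptotic form of the hyperbolic random graph with temperature $1/(1+s)$ \cite{KPKVB}.

As $N\to\infty$, the degree of $x$ becomes Poisson with mean proportional to $W_x^{1/(1+s)}$. Thus the degrees have power-law exponent $\tau$ for every $s$. For $s>0$, a positive fraction of the vertices lies in triangles. As $s\searrow0$ the triangles disappear, and the local limit tends to that of a generalized random graph with mean forward degree $\nu$. We will often use that
\begin{equation}\label{j}
p_{xy}\le W_xW_y\,j(x-y),\qquad j(x):=\min\{1,\lambda\vol(x)^{-1-s}\},\qquad \int j\le1+t_0 .
\end{equation}

\subsection{Quenched Ising model}

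Given the graph, let $\la\cdot\ra$ be the expectation for the measure on spins $\sigma_x\in\{-1,1\}$ proportional to $\exp(\beta\sum_{xy\in E}\sigma_x\sigma_y+B\sum_x\sigma_x)$. The {\em quenched magnetization} is
\[
M(\beta,B)=\lim_{N\to\infty}\frac1N\,\E\sum_x\la\sigma_x\ra,\qquad B>0 .
\]
The limit exists for the usual reasons. Cutting the torus into large cubes removes an arbitrarily small density of edges, so the quenched pressure converges, and its derivatives are concave in $B>0$. We put $\beta_c=\inf\{\beta\colon M(\beta,0^+)>0\}$, and $\chi(\beta,0^+)=\lim_{B\searrow0}M(\beta,B)/B$ for $\beta<\beta_c$.

\begin{definition}[Quenched critical exponents]
The exponents $\bb,\bd,\bg$ are defined by
\begin{align*}
M(\beta,0^+)&=(\beta-\beta_c)^{\bb+o(1)}&&\text{for }\beta\searrow\beta_c,\\
M(\beta_c,B)&=B^{1/\bd+o(1)}&&\text{for }B\searrow0,\\
\chi(\beta,0^+)&\asymp(\beta_c-\beta)^{-\bg}&&\text{for }\beta\nearrow\beta_c,
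\end{align*}
where $\asymp$ denotes equality up to positive constant factors.
\end{definition}

\subsection{Main results}

Let $\tau_s=5-12s^2/(2-s)$, and let $b(\tau,s)$ be the smaller root of
\begin{equation}\label{quad}
s(\tau-3-2s)\,b^2-(\tau-3+s+3s^2)\,b+1-s^2=0 .
\end{equation}
Then $b(\tau,s)>1/2$ exactly when $\tau<\tau_s$.

\begin{theorem}[Quenched critical exponents]\label{main}
Fix $d\ge1$, $\nu>1$ and a compact interval $I\subset(3,\infty)$. There exists $s_0>0$ such that the following holds for all $s\in(0,s_0)$, all $\tau\in I$ and all $\varphi$ satisfying Condition~\ref{cond}. We have $0<\beta_c<\infty$ and $M(\beta_c,0^+)=0$, and the critical exponents exist and equal
\begin{center}
\renewcommand{\arraystretch}{1.2}\renewcommand{\tabcolsep}{0.9cm}
\begin{tabular}{c|cc}
 & $\tau<\tau_s$ & $\tau\ge\tau_s$\\ \hline
$\bb$ & $b(\tau,s)$ & $1/2$\\
$\bd$ & $1+1/b(\tau,s)$ & $3$\\
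$\bg$ & $1$ & $1$
\end{tabular}
\end{center}
\end{theorem}

\begin{remark}[Comparison to locally tree-like graphs]
For fixed $\tau\in(3,5)$, equation \eqref{quad} gives
\[
\bd=\tau-2+\frac{(\tau-1)(\tau-2)}{\tau-3}\,s^2+O(s^3).
\]
Hence the values of $\bb$ and $\bd$ in \eqref{tree} fail for every small $s>0$, and the degree exponent does not determine the universality class. For $\tau\in[\tau_s,5)$ the exponents are those of the Curie-Weiss model, although the degrees have infinite fourth moment.
\end{remark}

The proof also describes the magnetization when both parameters move.

\begin{corollary}[Joint scaling]\label{joint}
In the setting of Theorem~\ref{main}, as $(\beta,B)\searrow(\beta_c,0)$,
\[
M(\beta,B)=\big((\beta-\beta_c)^{\bb}+B^{1/\bd}\big)^{1+o(1)} .
\]
\end{corollary}

\subsection{Discussion}

\paragraph{Heuristic for the exponents.}
We measure scales by volume. At criticality, the edges up to scale $v$ produce a susceptibility of order $v^s$, and the response to a field is linear up to magnetization $v^{-s\bb}$. A hub of weight $w$ exerts a field $wv^{-1-s}$ on scale $v$, whose linear response would be $w/v$. So the hub saturates its surroundings up to the scale $v_*=w^{1/(1-s\bb)}$. Its charge is the number $wv_*^{-s}=w^{k(\bb)}$ of edges that leave this region, where
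\begin{equation}\label{k}
k(b)=1-\frac{s}{1-sb}.
\end{equation}
Charges $W^\kappa$ have tail exponent $T/\kappa$. Putting this in place of $\tau-1$ in the tree formula gives the magnetization exponent
\begin{equation}\label{bk}
\mathfrak b(\kappa)=\max\Big\{\frac12,\frac{\kappa}{T-2\kappa}\Big\}.
\end{equation}
The values in Theorem~\ref{main} solve $\bb=\mathfrak b(k(\bb))$.

\paragraph{Method and earlier work.}
We build the graph scale by scale and follow a few observables by differential inequalities. This real-space renormalization, including the form of the cut-off, was introduced by Hutchcroft \cite{Hut} for homogeneous long-range percolation. He also points out that it applies to the long-range Ising model without disorder. We use the random-current and backbone methods of \cite{Aiz,AF}, and integrate differential inequalities in the manner of \cite{AF,ABF}.

The quenched average needs a substitute for the BK inequality. It comes from the fact that the weight of a given backbone or current cluster is a {\em decreasing} function of the rest of the graph, so that Harris' inequality decouples it from increasing observables. This leads to moment bounds resembling the tree-graph inequalities of \cite{AN}.

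\paragraph{Limitations.}
The proof needs $s$ to be small, and we make no claim for other $s$. The exponents $\bb$ and $\bd$ are obtained up to $o(1)$ in the power, so logarithmic corrections are not detected. We do not treat the low-temperature exponent $\bg'$.

\paragraph{Organisation of this paper.}
Section~\ref{sec-tools} develops the averaged correlation inequalities. Section~\ref{sec-flow} controls the renormalization flow and locates the critical point. Section~\ref{sec-charge} relates the charge of a hub to the critical magnetization. Section~\ref{sec-proof} proves Theorem~\ref{main} and Corollary~\ref{joint}. Table~\ref{symbols} lists the main notation.

\section{Averaged correlation inequalities}\label{sec-tools}

We write $\theta=\tanh\beta$ and only consider $\theta\in[1/(2\nu),\nu^{-3/4}]$. Fix $\zeta\in(0,1/10]$ such that $T\ge2+10\zeta$ for all $\tau\in I$ and all small $s$. We choose, in this order, a large $K\ge3T$, a large $v_0$, and a small $s$, with in particular
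\begin{equation}\label{small}
sK\le\zeta/100,\qquad sd\le1/2 .
\end{equation}
In Sections~\ref{sec-tools} and \ref{sec-flow}, constants $c,C$ depend only on $d,\nu,I,K$.

\subsection{Weighted observables}

Let $G$ be a finite graph with weights $W_x\ge1$. Put $S=\sum_xW_x\sigma_x$ and $W_A=\sum_{x\in A}W_x$. At zero field, define
\[
g_{xy}=\la\sigma_x\sigma_y\ra,\quad \chi_x=\sum_yg_{xy}W_y,\quad D_x=\sum_yg_{xy}W_y\chi_y,\quad Y_x=\sum_yg_{xy}^2W_y,\quad P_x=\partial_\beta\chi_x .
\]
Let $U_k$ be the $k$th joint cumulant of the spins, and $\la\,\cdot\,;\cdot\,\ra$ the covariance. All fields below are non-negative, and a spin pinned to $+1$ counts as an infinite field. We use four classical facts.
\begin{itemize}
\item {\em Griffiths.} Correlations are non-negative and increase with the couplings and fields.
\item {\em GHS} \cite{GHS}. $U_3\le0$. Hence $\la\sigma_x;\sigma_y\ra$ decreases with the fields. As a function of the field, $\la\sigma_x\ra$ is subadditive, and concave in non-negative directions.
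\item {\em Signs of cumulants} \cite{Leb,Shl}. At zero field, $U_4\le0$ and $U_6\ge0$.
\item {\em Lee-Yang} (see \cite{New}). In the field $(hW_x)_x$, $\la S\ra=\sum_i2h/(h^2+y_i^2)$ with $y_i$ real.
\end{itemize}
By the last fact, any average $\cM(h)$ of $\la S\ra$ over graphs satisfies
\begin{equation}\label{LY}
\cM(h)\ge h\,\partial_h\cM(0)-\frac{h^3}{6}|\partial_h^3\cM(0)|,\qquad |\partial^2_h\cM|\le\frac{6\cM}{h^2},\qquad \frac{h}{\cM(h)}\text{ is concave in }h^2,
\end{equation}
where the concavity follows from Cauchy-Schwarz.

Let $\la\cdot\ra^A$ be the zero-field state with the set $A$ pinned to $+1$. Define
\[
R_A=\la S\ra^A,\qquad J_u(A)=\sum_{y\sim u,\,y\notin A}\chi_y(G\sm A)\quad(u\in A).
\]
Then $R_{\{x\}}=\chi_x$, and $R_A$ increases with $A$. By GHS, for disjoint $A,A'$,
\begin{equation}\label{R}
R_A\le W_A+\beta\sum_{u\in A}J_u(A),\qquad R_{A\cup A'}\le R_A(G\sm A')+R_{A'}(G\sm A).
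\end{equation}

\subsection{Backbones and current clusters}

We need a version of the backbone expansion that is symmetric under reversal. Replace each vertex $x$ by an interval of length $W_x$, its {\em stick}, and attach the edges at independent uniform points. All quantities are eventually averaged over these points. Let $Z(G)=\sum_F\theta^{|F|}$, the sum being over edge sets with all degrees even.

Place the sources of a correlation function at distinct points of the sticks. An edge set in the high-temperature expansion then marks an even number of points on each stick, counting sources and ends of edges. Join the first to the second, the third to the fourth, and so on. The result consists of disjoint simple loops and paths, and the paths pair up the sources.

For a simple path $\gamma$, let $G\sm\gamma$ be the graph whose vertices are the remaining pieces of sticks and whose edges are those not touching $\gamma$. Put
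\[
\rho_G(\gamma)=\theta^{\#\text{edges of }\gamma}\,Z(G\sm\gamma)/Z(G).
\]
Then $g_{xy}$ is the total weight of the paths between any two given points of the sticks $x$ and $y$. The weights have two properties.
\begin{itemize}
\item[(B1)] $\rho_G(\gamma)$ decreases when edges are added to $G$ or pieces of sticks are joined. Indeed, an edge $xy$ multiplies $Z(G)$ by $1+\theta g_{xy}$, and it multiplies $Z(G\sm\gamma)$ by no more than this. A joint is an edge with $\theta=1$.
\item[(B2)] $\rho_G(\gamma_1\gamma_2)=\rho_G(\gamma_1)\rho_{G\sm\gamma_1}(\gamma_2)$, where the common endpoint is counted in $\gamma_2$.
\end{itemize}
A path is {\em stopped at $u$} if it ends on its first arrival at the stick $u$, which is then left intact. By (B2), the paths from a point of $x$ stopped at $u$ have total weight $g_{xu}$. By Griffiths, the paths from $x$ to $y$ that first visit $u_1,\dots,u_k$ in this order have weight at most $g_{xu_1}g_{u_1u_2}\cdots g_{u_ky}$. Together with (B1), this shows that adding a vertex $o$ or an edge $xy$ increases $g_{zz'}$ by at most
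\begin{equation}\label{incr}
(g_{zo}g_{oz'})(G+o)\qquad\text{or}\qquad\theta(g_{zx}g_{yz'}+g_{zy}g_{xz'})(G),\qquad\text{respectively.}
\end{equation}

Endpoints that are not specified are integrated over all sticks with respect to length. We write $W_\gamma$ for the total weight of the vertices visited by $\gamma$. Let $V_x$ be the total weight $\rho(\gamma)\rho(\gamma')$ of the pairs of paths that visit a common vertex, where $\gamma$ starts at a uniform point of the stick $x$. Then
\begin{equation}\label{UV}
|U_4(\sigma_x,S,S,S)|\le3V_x\le3\sum_ug_{xu}\chi_u^3 .
\end{equation}
For the first inequality, write the four-point function as a sum of $\rho_G(\gamma)\rho_{G\sm\gamma}(\gamma')$ over the three pairings. By (B1), this is at least $\rho_G(\gamma)\rho_G(\gamma')$ when $\gamma$ and $\gamma'$ have no common vertex. The second inequality is a union bound over the common vertex.

Two parts of a backbone may use the same vertex. The next expansion does not have this defect.

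\begin{lemma}[Current clusters]\label{lem-cl}
In any non-negative field there are weights $\mu^{zx}(A)\ge0$, indexed by sets $A\ni z,x$ of unpinned vertices, such that, with $\la\sigma_y\ra_{G\sm A}=0$ for $y\in A$,
\begin{equation}\label{cl}
\la\sigma_z;\sigma_x\ra=\sum_A\mu^{zx}(A),\qquad
\la\sigma_z;\sigma_x\sigma_y\ra=\sum_A\mu^{zx}(A)\la\sigma_y\ra_{G\sm A}+\sum_A\mu^{zy}(A)\la\sigma_x\ra_{G\sm A}.
\end{equation}
They decrease with the fields, and when vertices outside $A$ or edges not inside $A$ are added. At zero field, $\sum_{A\ni u}\mu^{zx}(A)=g_{zu}g_{ux}$, and adding a vertex $o$, pinned or not, gives
\begin{equation}\label{kill}
\mu_G^{zx}(A)-\mu_{G+o}^{zx}(A)\le2\beta\,\mu^{zx}_G(A)\sum_{y\sim o}\la\sigma_y\ra_G^A\qquad(A\not\ni o).
\end{equation}
\end{lemma}

\begin{proof}
Represent the field by a ghost vertex, and let $\mathcal Z_G$ be the total weight of sourceless currents. Let $\mathcal Z_G^2\,\mu^{zx}(A)$ be the weight of pairs of currents, with sources $\{z\}\triangle\{x\}$ and $\emptyset$, in whose sum the cluster of $z$ is $A$. The three identities follow from the switching lemma \cite{GHS,Aiz} by conditioning on this cluster.

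The weight $\mu^{zx}(A)$ equals $(\mathcal Z_{G\sm A}/\mathcal Z_G)^2$ times a function of the induced graph $G[A]$. Griffiths' inequality gives the monotonicity. Finally, $\log(\mathcal Z_{G+o}/\mathcal Z_G)=\int_0^\beta\sum_{y\sim o}\la\sigma_y\ra\,{\rm d}u$, where the neighbors of $o$ have field $u$, and similarly for $G\sm A$. By Griffiths and subadditivity, the two values of $\la\sigma_y\ra$ differ by at most $\la\sigma_y\ra^A_G$. This gives \eqref{kill}.
\end{proof}

We write $\mu^x=\sum_zW_z\mu^{zx}$. Applying \eqref{cl} with one vertex pinned, and summing over that vertex, gives at zero field
\begin{equation}\label{dbeta}
\partial_\beta\la S^2\ra=\sum_x\sum_A\mu^x(A)J_x(A).
\end{equation}

\subsection{Cut-off graphs and planting}

For $v\ge v_0$ put $L=L(v)=v^{1/K}$, $L_0=L(v_0)$ and $t=t(v)=t_0v^{-s}$. For $a\in[L_0,\infty]$, let $G^a_v$ be the graph on the vertices of weight at most $\ell=\ell(v)=\min\{a,L\}$, with edge probabilities
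\[
p_{xy}=\varphi\big(\lambda W_xW_y(\vol(x-y)^{-1-s}-v^{-1-s})_+\big).
\]
We omit $a$ when it is infinite. The graphs $G_v$ increase to the full graph.

For a translation-covariant function $H_x$ of $G=G^a_v$, put $\av{H}=N^{-1}\E\sum_xW_xH_x$. Define
\[
\bc=\av{\chi},\qquad X=\av{\chi^2}=\av{D},\qquad \bar Y=\av Y,\qquad \bar V=\av V,\qquad \bar P=\av P=\partial_\beta\bc ,
\]
and let $\cM_v^a(h)=N^{-1}\E\la S\ra$ in the field $(hW_x)_x$. We display $v$ and $a$ only when needed. Note that $\bc\ge\bar Y\ge1/2$.

A prime on these quantities denotes ${\rm d}/{\rm d}\log v$. As $v$ grows, edges and vertices are added one at a time. For a translation-invariant functional $F$ this gives
\begin{equation}\label{gen}
\Big(\frac{\E F}{N}\Big)'=\frac{st}{2vN}\,\E\sum_{x\ne y\colon\vol(x-y)\le v}W_xW_y\pi_{xy}\Delta_{xy}F+\one_{\{L<a\}}\frac TKL^{-T}\,\E\Delta_oF .
\end{equation}
Here $\Delta_{xy}$ and $\Delta_o$ are the increments from adding the edge $xy$, or a vertex $o$ of weight $L$ with its edges. Further, $\pi_{xy}=\one_{\{x\not\sim y\}}\varphi'/(1-\varphi)$, so that by Condition~\ref{cond},
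\begin{equation}\label{pi}
0\le1-\pi_{xy}\le p_{xy}+\one_{\{x\sim y\}} .
\end{equation}

To {\em plant} a finite graph $\Gamma$, whose vertices have positions and weights, we add it to $G$ and join its vertices to those of $G$ independently with probabilities $p_{xy}$. The result is written $G+\Gamma$.

\begin{lemma}[Planting]\label{lem-plant}
Let $\mu(G,A)\ge0$ decrease, and $F(G,A)\ge0$ increase, when vertices outside $A$ or edges not inside $A$ are added. Put $\widehat F(\Gamma)=\E F(G+\Gamma,V(\Gamma))$. Then
\[
\E\sum_A\mu(G,A)F(G,A)\le\E\sum_A\mu(G,A)\widehat F(G[A]).
\]
The same holds in the presence of previously planted vertices, inside or outside $A$.
\end{lemma}

\begin{proof}
By the Mecke formula, the sum over $A$ is an integral over $\Gamma=G[A]$ of expectations in $G+\Gamma$. Given $\Gamma$, the rest of the graph consists of a Poisson process and independent edges. Harris' inequality then gives $\E[\mu F]\le\E[\mu]\E[F]$. See \cite[Section 2.3]{HHLM} for both tools.
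\end{proof}

The lemma applies to the cluster weights, and by (B1) to the total weight of paths visiting exactly the set $A$. For a planted set $A$, \eqref{j} and \eqref{R} give
\begin{equation}\label{first}
\E J_u(A)\le C\bc\,W_u,\qquad \E R_A\le C\bc\,W_A .
\end{equation}
For a single planted vertex $o$ of weight $w$, we write $R=R_{\{o\}}$, $\bar R=\E R$ and $m_u=\la\sigma_u\ra^{\{o\}}$. Quantities such as $g_{xy}$ and $\chi_x$ still refer to $G$ without $o$. Since $m_u\le\beta\sum_{y\sim o}g_{yu}$, for $H\ge0$ we have
\begin{equation}\label{star}
\E\sum_{u\ne o}W_um_uH_u\le Cw\av{\chi H}.
\end{equation}

\begin{lemma}[Differential inequalities]\label{lem-diff}
For all $v\ge v_0$ and $h>0$, the function $\cM=\cM^a_v$ satisfies
\begin{equation}\label{burg}
\cM'\le\theta st\,\cM\,\partial_h\cM+CL^{1-T}/h,\qquad \partial_\beta\cM\le C\cM\,\partial_h\cM ,
\end{equation}
and the second bound also holds for the full graph. Moreover,
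\begin{equation}\label{lip}
\partial_\beta\bc\le C\bc^2,\qquad \partial_\beta\bar R\le C\bc\bar R .
\end{equation}
Finally, $\bc\le CN^{-1}\E\sum_{x,y}g_{xy}$, and $\cM(h)\le CN^{-1}\E\sum_x\la\sigma_x\ra$ in the field $(hW_x)_x$ when $h\le1$.
\end{lemma}

\begin{proof}
We have
\begin{equation}\label{edge}
\Delta_{xy}\la S\ra=\frac{\theta\la S;\sigma_x\sigma_y\ra}{1+\theta\la\sigma_x\sigma_y\ra},\qquad \partial_\beta\la S\ra=\sum_{xy\in E}\la S;\sigma_x\sigma_y\ra .
\end{equation}
Insert \eqref{cl} and plant $A$. The sum over $y$ of $W_y\la\sigma_y\ra_{G\sm A}$ then has density $\cM$, and the remaining sum over $A$ is $\la S;\sigma_x\ra$. This gives the terms with $\cM\,\partial_h\cM$. By concavity $\la S;\sigma_y\ra\le1/h$, so $\Delta_o\la S\ra\le L+\beta\deg(o)/h$. This proves \eqref{burg} for $h\le1$. For $h>1$, use in addition that $\partial_h$ plays no role in the vertex term, which is then at most $CL^{1-T}$; we read $1/h$ in \eqref{burg} as $\max\{1,1/h\}$, and only use $h\le1$. The proof of \eqref{lip} is the same, using \eqref{dbeta} and $\la S;\sigma_x\ra^{\{o\}}\le\chi_x$.

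For the last claim, \eqref{first} gives
\begin{equation}\label{heavy}
\av{\chi\one_{\{W>\xi\}}}\le C\xi^{2-T}\bc .
\end{equation}
Turning on the couplings at $x$ and using \eqref{cl} gives $\la\sigma_x\ra\le hW_x+\beta\sum_{y\sim x}\la\sigma_y\ra_{G\sm x}$. Hence $\av{\la\sigma\ra\one_{\{W>\xi\}}}\le C\xi^{2-T}\cM$. For a large constant $\xi$, the vertices of weight at most $\xi$ therefore carry half of $\bc$ and half of $\cM$.
\end{proof}

\subsection{Moment bounds}

The following lemma bounds all moments in terms of the second one.

\begin{lemma}[Moments of the response]\label{lem-mom}
Suppose that $X\le L$. For every planted set $A$, every $u\in A$ and every integer $p\ge1$,
\[
\E[R_A^p]\le C_p\bc^pW_A(W_A+L)^{p-1},\qquad \E[J_u(A)R_A^{p-1}]\le C_p\bc^pW_u(W_A+L)^{p-1}.
\]
In particular, $\av{\chi^p}\le C_p\bc^pL^{p-1}$.
\end{lemma}

\begin{proof}
By \eqref{R}, the second bound implies the first. For $p=1$ it is \eqref{first}. We assume the first bound for $p$ and prove the second for $p+1$.

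Let $\omega^x(A)$ be the sum of $W_z\rho(\gamma)$ over all $z$ and all paths from a uniform point of $x$, stopped at $z$, that visit exactly the set $A$. Then $\sum_A\omega^x(A)=\chi_x$ and $\sum_A\omega^x(A)W_A\le D_x$.

Let $\Lambda=C_1L$ with $C_1\ge1$ large. Take a path with $W_\gamma>2\Lambda$, and consider its stopped initial segments $\gamma_1$ with $W_{\gamma_1}\le2\Lambda$. The weights of their last vertices add up to at least $\Lambda$. If $\gamma_1$ visits the set $A$, its continuations have total weight at most $R_A$. Hence
\begin{equation}\label{cut}
\chi_x\le\sum_{W_A\le2\Lambda}\omega^x(A)\Big(1+\frac{R_A}\Lambda\Big)\le\sum_{W_A\le2\Lambda}\omega^x(A)\Big(3+\frac\beta\Lambda\sum_{z\in A}J_z(A)\Big).
\end{equation}

Now let $A_0$ be the planted set. Apply \eqref{cut} repeatedly to the terms of $J_u(A_0)$, each time in the graph from which the earlier sets are deleted. The procedure ends because the graph is finite. It gives
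\[
J_u(A_0)\le3\sum_{k\ge1}\sum_{A_1,\dots,A_k}\Omega_k ,
\]
where the sets are disjoint and $W_{A_i}\le2\Lambda$ for $i\ge1$. The weight $\Omega_k$ is $(\beta/\Lambda)^{k-1}$ times a sum of products of $k$ factors $\omega$. By (B1), it decreases with the graph outside $A_0\cup\dots\cup A_k$.

Let $a_k=\E\sum\Omega_k$ and $b_k=\E\sum\Omega_kW_{A_k}$. Then $a_1\le C\bc W_u$ and $b_1\le CXW_u$. For $k\ge2$, bound the sum over $A_k$ by $\chi_y$ or $D_y$, which are increasing, and plant $A_0\cup\dots\cup A_{k-1}$. This yields
\[
a_k\le C\bc\,b_{k-1}/\Lambda,\qquad b_k\le CXb_{k-1}/\Lambda\le b_{k-1}/2 ,
\]
so that $a_k\le C2^{-k}\bc W_u$. Finally, use $R_{A_0}\le R_{A_0\cup\dots\cup A_k}$ and plant this union. By the induction hypothesis,
\[
\E[J_u(A_0)R_{A_0}^p]\le C\sum_k2^{-k}\bc W_u\cdot C_p\bc^p(W_{A_0}+2k\Lambda+L)^p ,
\]
which is the required bound.
\end{proof}

\section{The renormalization flow}\label{sec-flow}

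Call $v\in[v_0,\sqrt N]$ {\em admissible} for $(\beta,a)$ if $\theta t\bc\le10$ on the whole interval $[v_0,v]$. By \eqref{small},
\begin{equation}\label{adm}
\bc\le Cv^s\le CL^{\zeta/100}\qquad\text{for admissible }v.
\end{equation}
In Sections~\ref{sec-edge} and \ref{sec-vertex} we assume that $v$ is admissible and $X\le L$. Proposition~\ref{prop-flow} shows that the first assumption implies the second.

\subsection{Adding an edge}\label{sec-edge}

Call $H_x\ge0$ {\em tame} if $\av{H^p}^{1/p}\le C_pL^{n}$ for all $p$, with an absolute constant $n$. Weights, degrees and $\chi_x$ are tame, and so are products of tame functions. Tameness is also preserved by $H_x\mapsto\sum_yq_{xy}W_yH_y$, where $q_{xy}$ is $g_{xy}$, $p_{xy}$ or $\one_{\{x\sim y\}}$. Indeed, $q_x=\sum_yq_{xy}W_y$ is tame, and by H\"older and the symmetry of $q$, the $p$th moment of the new function is at most $\av{q^{2p-1}}^{1/2}\av{qH^{2p}}^{1/2}$.

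It follows that $D_x$, $Y_x$, $V_x$ and $P_x$ are tame. Here we use \eqref{UV} and the bound $\partial_\beta g_{xy}\le\sum_{u\sim u'}g_{xu}g_{u'y}$, where the sum is over ordered pairs. Only finitely many absolute powers $L^n$ occur in this paper, and we take $K$ so large that all of them are at most $v^{1/6}$.

\begin{lemma}[Decorrelation]\label{lem-dec}
Let $H$ be tame. Let $F_y\ge0$ increase with the graph, and suppose that the decrease $\Delta_z$ of $\sum_yW_yF_y$ caused by deleting the vertex $z$ is tame. Then
\[
\frac1{vN}\,\E\sum_{x\ne y\colon\vol(x-y)\le v}W_xW_y\pi_{xy}H_xF_y=\av H\av F+O(v^{-1/3}).
\]
This applies to $F=\chi$, $\chi^2$ and $Y$.
\end{lemma}

\begin{proof}
Since $F_z\le\Delta_z$ is tame, \eqref{pi} allows us to replace $\pi_{xy}$ by $1$ at cost $CL^n/v$. For a point $x$ of the torus, let $\tilde F(x)=v^{-1}\sum_{\vol(x-y)\le v}W_yF_y$, which has mean $\av F$.

The Poincar\'e inequality for the random connection model \cite[Section 5]{LNS} states that $\Var f\le\E\sum_z(f(G)-f(G\sm z))^2$. Deleting $z$ changes $\tilde F(x)$ by at most $\Delta_z/v$, and the integral of the change over $x$ is $\Delta_z$. Averaging over $x$ gives $\Var\tilde F(x)\le CL^n/v$. Adding a vertex at $x$ changes $\tilde F(x)$ by at most $\Delta_x/v$. The claim now follows from the Mecke formula and Cauchy-Schwarz.

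By \eqref{incr}, in the three examples $\Delta_z$ is at most $\chi_z^2$, $2\chi_zD_z$ and $2\chi_z^2$.
\end{proof}

\begin{lemma}[Contribution of edges]\label{lem-edge}
Up to errors $O(v^{-1/3})$, the first term of \eqref{gen} equals $\theta st\bc^2$ for $\bc'$. Up to such errors, it is
\[
\begin{array}{llll}
\text{at most }\theta^2st\bar Y^2&\text{for }\bar Y',\quad&\text{at most }2\theta st\bc X+2st\bar YX&\text{for }X',\\[2pt]
\text{at most }4\theta st\bc\bar V+2stX^2&\text{for }\bar V',\quad&\text{at least }2\theta st\bc\bar P+(1-\theta^2)st\bc^2&\text{for }\bar P'.
\end{array}
\]
\end{lemma}

\begin{proof}
Write ${\rm err}$ for non-negative terms with $N^{-1}\E\sum_{x,y}W_xW_y\,{\rm err}\le CL^n$. They contribute $O(L^n/v)$ to \eqref{gen}. With $U_{xy}=U_4(\sigma_x,\sigma_y,S,S)$, by \eqref{UV},
\begin{equation}\label{S2}
\Delta_{xy}\la S^2\ra=\frac{\theta(2\chi_x\chi_y+U_{xy})}{1+\theta g_{xy}}=2\theta\chi_x\chi_y-{\rm err}.
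\end{equation}
From \eqref{incr} we obtain
\begin{align*}
\Delta_{xy}\textstyle\sum_zW_zY_z&\le2\theta^2Y_xY_y+{\rm err},\\
\Delta_{xy}\textstyle\sum_zW_z\chi_z^2&\le2\theta(D_x\chi_y+D_y\chi_x)+2(Y_x\chi_y^2+Y_y\chi_x^2).
\end{align*}

For $V$, pairs of paths that do not use $xy$ lose weight, by (B1). The paths that use $xy$ have total weight at most $2\theta\chi_x\chi_y$. If exactly one path of a pair uses $xy$, split it there, keep a part that meets the other path, and sum over the remaining part by (B2). There are two choices of the path and two orientations, so
\[
\Delta_{xy}\textstyle\sum_zW_zV_z\le4\theta(V_x\chi_y+V_y\chi_x)+4\chi_x^2\chi_y^2 .
\]

For $P$, we differentiate the exact formula in \eqref{S2} with respect to $\beta$. The derivative of $U_4$ with respect to the coupling of an edge $uu'$ is $U_6$ plus eight terms of the form $gU_4$. Since $U_6\ge0$,
\[
\sum_{x,y}W_xW_y(\partial_\beta U_{xy})_-\le4\sum_{u\sim u'}\chi_u|U_4(\sigma_{u'},S,S,S)| .
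\]
All other unwanted terms are products of tame functions with $|U_{xy}|$, $g_{xy}$ or $\partial_\beta g_{xy}$. Hence
\[
\Delta_{xy}\textstyle\sum_zW_zP_z\ge2\theta(P_x\chi_y+P_y\chi_x)+2(1-\theta^2)\chi_x\chi_y-{\rm err}.
\]
Lemma~\ref{lem-dec} now gives all five claims.
\end{proof}

\subsection{Adding a vertex}\label{sec-vertex}

\begin{lemma}[Contribution of a vertex]\label{lem-vertex}
If $o$ has weight $w\ge L$, then $\E R^p\le C_p(\bc w)^p$ and $\Var R\le C\bc wX$. If $w=L$, then
\[
\begin{array}{ll}
\E\Delta_o\la S^2\ra=\bar R^2+O(\bc LX),\qquad&\E\Delta_o\sum_zW_zY_z\le C\bc^2L^2,\\[2pt]
\E\Delta_o\sum_zW_z\chi_z^2\le C\bc^3L^3,&\E\Delta_o\sum_zW_zP_z\ge-C\bc^3L^2 .
\end{array}
\]
If moreover $X\le CL^{1-8\zeta}$, then $\E\Delta_o\sum_zW_zV_z\le C\bar R^4+CL^{4-3\zeta}$.
\end{lemma}

\begin{proof}
{\bf Moments of $R$.} The first bound is Lemma~\ref{lem-mom}. Next, $R-w$ is the total weight of the paths that start in $G$ and are stopped at $o$. Let $A$ be the set such a path visits before $o$. By \eqref{star},
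\begin{equation}\label{len}
\E\sum_\gamma\rho(\gamma)W_A\le\E\sum_{u\ne o}W_u\chi_um_u\le CwX .
\end{equation}
By \eqref{R}, $R\le R((G+o)\sm A)+R_A(G)$. Planting $A$ and using \eqref{first} gives $\E[(R-w)R]\le(\bar R-w)\bar R+C\bc wX$, which is the variance bound.

{\bf The terms $Y$ and $X$.} By \eqref{incr}, the increment of $\sum W_zY_z$ is at most $2R^2$, and $\Delta_o\chi_u\le m_uR$. So the increment of $\sum W_z\chi_z^2$ is at most $2R^3+\sum_{u\ne o}W_um_u\chi_u^2$. Now use \eqref{star} and Lemma~\ref{lem-mom}.

{\bf The terms $\chi$ and $P$.} By translation invariance we may take $o$ uniform on the torus. Given $G$, the average of $\sum_{y\sim o}\la\sigma_y\ra^A_G$ is then at most $CLR_A/N$. By \eqref{cl},
\[
\Delta_o\la S^2\ra=R^2-\sum_xW_x\sum_{A\not\ni o}\big(\mu^x_G(A)-\mu^x_{G+o}(A)\big).
\]
By \eqref{kill} and planting, the mean of the last sum is at most
\[
CL\bc\,N^{-1}\E\sum_{x,A}W_x\mu^x(A)W_A=CL\bc X .
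\]
In \eqref{dbeta}, adding $o$ creates new non-negative terms and increases $J_x(A)$. By \eqref{kill}, planting and Lemma~\ref{lem-mom}, the mean loss is at most
\[
\frac{CL}N\,\E\sum_{x,A}\mu^x(A)J_x(A)R_A\le CL\bc^2(X+\bc L).
\]

{\bf The term $V$.} Pairs of paths that avoid $o$ lose weight. Pairs in which both paths visit $o$ have weight at most $R^4$. By Cauchy-Schwarz and \eqref{adm},
\[
\E(R-\bar R)^4\le C(\Var R)^{1/2}(\E R^6)^{1/2}\le CL^{4-3\zeta}.
\]

It remains to treat pairs in which $\gamma'$ avoids $o$ and visits a set $A$, while $\gamma$ visits both $o$ and $A$. After possibly reversing $\gamma$, it visits $A$ after its first visit to $o$. Split it at that first visit and at the next visit to $A$. By (B1), (B2) and \eqref{R}, these paths $\gamma$ have weight at most
\[
2R_{A\cup\{o\}}^2\Phi\le4\big(R_A(G)^2+\tilde R^2\big)\Phi,\qquad \Phi=\sum_{u\in A}\ \sum_{y\sim u,\,y\notin A}g_{oy}((G+o)\sm A),
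\]
where $\tilde R=R((G+o)\sm A)$. We bound $\rho_{G+o}(\gamma')$ by $\rho_G(\gamma')$ and plant $A$.

For the first term, averaging $\Phi$ over $o$ gives at most $CLN^{-1}(W_A+\sum_uJ_u(A))$. For the second, averaging over the edges at $A$ and the position of $A$ relative to $o$ gives $\E[\tilde R^2\Phi]\le CN^{-1}W_A\E R^3$. By Lemma~\ref{lem-mom}, the total contribution is at most
\begin{equation}\label{cross}
C\bc^3L\,N^{-1}\E\sum_{\gamma'}\rho(\gamma')W_{\gamma'}(W_{\gamma'}+L)^2 .
\end{equation}
Let $n_k=N^{-1}\E\sum_{\gamma'}\rho(\gamma')W_{\gamma'}^k$. Ordering the marked vertices by first visit gives
\[
\sum_{\gamma'}\rho(\gamma')W_{\gamma'}^k\le k!\sum_{u_0,\dots,u_{k+1}}W_{u_0}g_{u_0u_1}W_{u_1}\cdots g_{u_ku_{k+1}}W_{u_{k+1}}\le k!\sum_xW_x\chi_x^{k+1}.
\]
The last step is H\"older's inequality for the Markov chain with transition probabilities $g_{xy}W_y/\chi_x$ and stationary measure $W_x\chi_x$. Thus $n_1\le X$, $n_5\le C\bc^6L^5$ and $n_3\le(n_1n_5)^{1/2}\le C\bc^3L^{3-4\zeta}$. So \eqref{cross} is at most $CL^{4-3\zeta}$.
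\end{proof}

\subsection{Solution of the flow}

Define the {\em charge} of a vertex of weight $w\ge L_0$ and the distance to the critical trajectory by
\[
Q(w)=\bar R/\bc\quad\text{in }G_{w^K}+o,\qquad\qquad e_v=1/\bc_v-\theta t(v).
\]
By \eqref{first}, $Q(w)\le Cw$.

\begin{proposition}[The flow]\label{prop-flow}
Let $v$ be admissible for $(\beta,a)$. Then $X\le CL^{1-8\zeta}\le L/2$, and the following hold.
\begin{itemize}
\item[(a)] For $v_1\in[v_0,v]$,
\[
e_{v_1}-e_v=\int_{\ell(v_1)}^{\ell(v)}\big(Q(w)^2+O(w^{2-7\zeta})\big)\frac{T\,{\rm d}w}{w^{T+1}}+O(v_1^{-1/3})=O\big(L(v_1)^{2-T}\big).
\]
\item[(b)] $\bar V\le C(v_0)\,\bc^4\big(1+\int_{L_0}^{\ell}(Q(w)^4+w^{4-3\zeta})w^{-T-1}{\rm d}w\big)$.
\item[(c)] If $v^s\ge2$, then $\partial_\beta\bc\ge c\bc^2$.
\end{itemize}
\end{proposition}

\begin{proof}
For fixed $v_0$, the mean degrees in $G_{v_0}$ tend to zero as $s\searrow0$, uniformly in $N$ and the weights. By comparison with a branching process, $\bc$ and $\bar Y$ tend to $\E[W^2\one_{\{W\le L_0\}}]$, and $X$ tends to $\E[W^3\one_{\{W\le L_0\}}]$. So for small $s$, at $v=v_0$,
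\begin{equation}\label{init}
e_{v_0}=\frac{1-\theta\nu}{\E[W^2]}+O(L_0^{2-T}),\qquad \bar Y\le\E[W^2],\qquad X\le CL_0^{(3-T+\zeta)_+},\qquad t(v_0)\ge\tfrac34t_0 .
\end{equation}

As long as $X\le L$, we may use Lemmas~\ref{lem-edge} and \ref{lem-vertex}. Note that $t'=-st$ and $v^{-1/3}\le L^{-T}$. First, $(1/\bar Y)'\ge-\theta^2st-CL^{-9\zeta}$, so
\[
1/\bar Y\ge(1-\theta^2\nu)/\E[W^2]-CL_0^{-9\zeta}\ge c .
\]
Adding a vertex increases $\la S^2\ra$, so $\bc'\ge\theta st\bc^2-Cv^{-1/3}$. The leading terms cancel in $(X/\bc^2)'$, which leaves
\[
(X/\bc^2)'\le C(st+v^{-1/3})(1+X/\bc^2)+C\bc L^{3-T}\one_{\{L<a\}} .
\]
By Gronwall's lemma and \eqref{adm},
\begin{equation}\label{Xb}
X/\bc^2\le C\ell^{(3-T+\zeta)_+}\le CL^{1-9\zeta}.
\end{equation}
Hence $X\le CL^{1-8\zeta}\le L/2$ if $v_0$ is large. By continuity, $X\le L$ holds at all admissible scales.

Part (a) now follows by integrating $(1/\bc)'=-\bc'/\bc^2$. For (b), the same cancellation gives
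\[
(\bar V/\bc^4)'\le Cv^{-1/3}(1+\bar V/\bc^4)+2st(X/\bc^2)^2+CL^{-T}\big(Q(L)^4+L^{4-3\zeta}\big)\one_{\{L<a\}} .
\]
By \eqref{Xb} and $2(3-T+\zeta)\le4-3\zeta-T$, the middle term integrates to at most $C(1+\ell^{4-3\zeta-T})$. This proves (b).

For (c), using $\bar P\le C\bc^2$ from \eqref{lip}, we get
\[
(\bar P/\bc^2)'\ge(1-\theta^2)st-C\bc L^{2-T}.
\]
So $\bar P/\bc^2\ge(1-\theta^2)t_0/4-CL_0^{-9\zeta}\ge c$ when $v^s\ge2$.
\end{proof}

\subsection{The critical trajectory}

\begin{lemma}[Critical trajectory]\label{lem-crit}
There exist $\beta_*$, with $\tanh\beta_*\in(1/(2\nu),\nu^{-3/4})$, and a sequence $N\to\infty$ with the following property. At $\beta_*$, for each $v\ge v_0$ and all large $N$ in the sequence, $v$ is admissible for every $a$, and
\begin{equation}\label{crit}
1/\bc_v=\theta t(v)+O(L^{2-T}),\qquad \tfrac12\le\theta t(v)\bc_v\le2 .
\end{equation}
If $v\ge a^K$, then also
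\begin{equation}\label{shift}
1/\bc^a_v=\theta t(v)+\int_a^{a^{T/(T-2)}}Q(w)^2\,\frac{T\,{\rm d}w}{w^{T+1}}+O(a^{2-7\zeta-T}).
\end{equation}
\end{lemma}

\begin{proof}
Take $a=\infty$. For large $v_0$, the error $O(L(v_1)^{2-T})$ in Proposition~\ref{prop-flow}(a) is at most $\theta t(v_1)/10$. For $\theta=1/(2\nu)$, \eqref{init} shows that $e_v$ stays positive, so $\sqrt N$ is admissible. For $\theta=\nu^{-3/4}$ we have $e_v\le-c$ at admissible scales. Since $e_v>-\theta t(v)$, the scale $\sqrt N$ is then not admissible for large $N$.

Let $\beta_N$ be the largest $\beta$ for which $\sqrt N$ is admissible. At $\beta_N$ we have $\theta t\bc=10$ at some scale $v_1$, so $e_{v_1}=-\frac9{10}\theta t(v_1)$. It follows that $-\theta t(\sqrt N)<e_{\sqrt N}<0$. Thus $|e_v|\le CL^{2-T}+o(1)$ as $N\to\infty$.

Choose a sequence along which $\beta_N\to\beta_*$. By \eqref{lip}, $1/\bc$ is uniformly Lipschitz in $\beta$. This gives \eqref{crit}, and admissibility for every $a$ by monotonicity. By \eqref{init}, $\beta_*$ is an interior point.

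The graphs $G_v$ and $G^a_v$ agree up to $v=a^K$. To get \eqref{shift}, apply Proposition~\ref{prop-flow}(a) to $G^a$ on $[a^K,v]$ and to $G$ on $[a^K,a^{KT/(T-2)}]$, and use \eqref{crit} at the last scale.
\end{proof}

\section{Charges of hubs and the critical magnetization}\label{sec-charge}

From now on, $N$ runs along the sequence of Lemma~\ref{lem-crit}. Each estimate holds once $N$ exceeds a threshold that is locally bounded in the parameters $v,w,a,h$. Constants may now depend on $s$, $v_0$ and the exponents in the statements, but not on these parameters or on $N$.

We write $\cM_\infty(\beta,h)$ for the limit of $N^{-1}\E\la S\ra$ on the full graph in the field $(hW_x)_x$. It exists for the same reason as $M$, and $M(\beta,h)\le\cM_\infty(\beta,h)$. By \eqref{burg}, for fixed $h\le1$,
\begin{equation}\label{approx}
\cM_\infty(\beta,h)\le\liminf_{N\to\infty}\cM_v(h)+C\big(t(v)+L^{1-T}\big)/h .
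\end{equation}

In this section $\beta=\beta_*$. We consider exponents $b\in(0,\bar b]$, where $\bar b=1+1/(T-2)$, and $\kappa\in[1-2s,1]$. By \eqref{small}, $s(1+b)\le1/K$ and $k(b)\in(1-2s,1)$. We study the bound
\begin{equation}\tag{$H_b$}
\cM_\infty(\beta_*,h)\le Ch^{b/(1+b)}\qquad\text{for all }h>0 .
\end{equation}

\subsection{The mean-field bound}

\begin{proposition}[Mean-field bound]\label{prop-mf}
$(H_b)$ holds for every $b<1/2$.
\end{proposition}

\begin{proof}
For large $v$, put $m=v^{-s}$, so that $t(v)=t_0m$. Say that $\eta\in[m^3,1]$ is {\em good at $v$} if
\[
\cM_v\big(m(\theta t(v)+\eta m^2)\big)\le m .
\]
Since $\cM_v(1)\le\E[W]$, the concavity in \eqref{LY} gives $h/\cM_v(h)\ge1/\bc_v+ch^2$ for $h\le1$. By \eqref{crit}, some $\eta=cm^2$ is therefore good at $v$.

Let $\eta$ be good at $v$. For $u\ge v$ put
\[
h(u)=m(\theta t(v)+\eta m^2)-(m+m^8)\,\theta\,(t(v)-t(u))\ \ge\ m\big(\theta t(u)+\tfrac34\eta m^2\big).
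\]
As long as $\cM_u(h(u))\le m+m^8$, \eqref{burg} bounds its derivative in $\log u$ by $CL(u)^{1-T}m^{-6}$. By \eqref{small}, the integral of this bound is less than $m^8$. Hence
\begin{equation}\label{char}
\cM_u\big(m(\theta t(u)+\tfrac34\eta m^2)\big)\le m+m^8\qquad\text{for all }u\ge v .
\end{equation}

Take $u=v^2$, and let $h_1\asymp m^3$ be the field in \eqref{char}. Then $h_1/\cM_u(h_1)\ge1/\bc_u+\eta m^2/2$. For $h\asymp m^4$, concavity and \eqref{crit} give
\[
h/\cM_u(h)\ge1/\bc_u+(h/h_1)^2\eta m^2/2\ge\theta t(u)+c\eta m^4 .
\]
So $c\eta$ is good at $v^2$. Starting from an interval $[v_1,v_1^2]$ and iterating, we find at every large $v$ a good $\eta\ge c(\log v)^{-C}$. Letting $u\to\infty$ in \eqref{char} gives $\cM_\infty(\beta_*,\frac34\eta m^3)\le2m$, which proves the claim.
\end{proof}

\subsection{Upper bound on the charge}

\begin{lemma}[Exponential decay]\label{lem-decay}
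In $G^a_v$, let $f(r)=N^{-1}\E\sum_{|z-z'|>r}W_zW_{z'}g_{zz'}$. Then $f(r)\le C\bc\exp(-cr/v^{1/d})$.
\end{lemma}

\begin{proof}
Let $r_0=C_1v^{1/d}$ exceed the length of every edge. Around $z$, draw a sphere with uniform radius in $[r_0,2r_0]$, and raise the couplings of the edges crossing it from $0$ to $\beta$. For $|z-z'|>r+3r_0$, this raises $g_{zz'}$ from $0$ to its true value.

By \eqref{cl} with $z'$ pinned, the derivative is a sum of $\mu^{zx}(A)g_{yz'}(G\sm A)$ over crossing edges $xy$, and here $|y-z'|>r$. Plant $A$ and use $\sum_A\mu^{zx}(A)\le g_{zx}$. An edge crosses the sphere with probability at most $|x-y|/r_0$. Therefore
\[
f(r+3r_0)\le C\bc f(r)\int_{\vol(x)\le v}j(x)\frac{|x|}{r_0}\,{\rm d}x\le\frac{C\bc v^{-s}}{C_1}f(r)\le\frac{f(r)}2
\]
for large $C_1$, where we used $sd\le1/2$.
\end{proof}

\begin{proposition}[Screening]\label{prop-up}
Assume $(H_b)$, and let $\kappa>k(b)$. Let $o$ have weight $w$, and let $a\ge\sqrt w$ and $v\ge w^2$. Then $\bar R\le Cw^\kappa\bc$ in $G^a_v+o$. In particular, $Q(w)\le Cw^\kappa$.
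\end{proposition}

\begin{proof}
We may assume that $w$ is large. We join $o$ to the other vertices with the probabilities of the full graph. This increases $\bar R$, and \eqref{j} still holds. We follow $\bar R$ as $v$ increases from $v_0$, where $\bar R\le Cw$.

{\bf Step 1: a differential inequality.} When a vertex $z$ of weight $L$ is added, $R$ increases by at most the weight of the paths that visit $z$ before being stopped at $o$. Let $\gamma$ be the part stopped at $z$, and let $A$ be the set it visits. The continuations have weight at most
\[
\la\sigma_o\ra^A\le\beta\sum_{u\in A}\ \sum_{y\sim u,\,y\notin A}g_{yo}\big((G+z+o)\sm A\big).
\]
Bound $\rho(\gamma)$ by its value without $o$, plant $A$, and integrate over the position of $z$. By \eqref{j} and \eqref{len}, the result is at most $C\bar R\,\E\sum_\gamma\rho(\gamma)W_\gamma\le C\bar R\bc L^2$.

Let $\bar m(y)$ and $\bar c(x)$ be the spatial densities of the means of $\sum_{y\ne o}W_ym_y$ and $\sum_xW_x\la S;\sigma_x\ra^{\{o\}}$. Treating new edges as in Lemma~\ref{lem-diff}, we obtain
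\begin{equation}\label{Rflow}
\bar R'\le\frac{\theta st}v\iint_{\vol(x-y)\le v}\bar c(x)\bar m(y)\,{\rm d}x\,{\rm d}y+CL^{-9\zeta}\bar R,\qquad\text{where }\bar c\le\bc .
\end{equation}

{\bf Step 2: no growth in the screened region.} Let $\eps\in(0,s)$ be small, and put $v_1=w^{1/(1-sb+3\eps)}$. For $v\le v_1$, let $h=v^{-s(1+b)+\eps}$, and let $r$ be the radius of a ball of volume $v^{1+\eps}$. Call a vertex $z$ {\em near} if $|z-o|\le r$ and $W_z\le1/(2h)$. Since $\lambda wv^{-(1+s)(1+\eps)}\ge2h$, each near vertex is joined to $o$ with probability at least $hW_z$.

Thin the neighbors of $o$ to a set $A$ that, given $G$, contains each near $z$ independently with probability exactly $hW_z$. By GHS, $\la\sigma_x;\sigma_z\ra^{\{o\}}\le\la\sigma_x;\sigma_z\ra_{\beta\one_A}$, where the subscript denotes the field. Switching on the field $\beta$ at $z$ multiplies this covariance by $(1-\theta^2)/(1+\theta\la\sigma_z\ra)^2\ge{\rm e}^{-2\beta}$. Averaging over $A$ and using concavity,
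\[
h\sum_{z\text{ near}}W_z\,\E_A\la\sigma_x;\sigma_z\ra_{\beta\one_A}\le C\,\E_A\sum_{z\in A}\la\sigma_x;\sigma_z\ra_{\beta\one_A}\le C\,\E_A\la\sigma_x\ra_{\beta\one_A}.
\]
By monotonicity and concavity again,
\[
\E_A\la\sigma_x\ra_{\beta\one_A}\le\E_A\la\sigma_x\ra_{\beta hW+\beta\one_A}\le\la\sigma_x\ra_{\beta hW}+\sum_z\beta hW_z\la\sigma_x;\sigma_z\ra_{\beta hW}\le2\la\sigma_x\ra_{\beta hW}.
\]
By $(H_b)$, the near vertices thus contribute at most $Ch^{-1/(1+b)}=Cv^{s-\eps/(1+b)}$ to $\bar c(x)$. If $|x-o|\le r/2$, the others contribute at most $C\bc h^{T-2}+f(r/2)$, by \eqref{heavy}. So by Lemma~\ref{lem-decay}, $\bar c(x)\le Cv^{s-\eps'}$ for these $x$, with some $\eps'>0$.

On the other hand, $m_y\le\beta\sum_{z\sim o}g_{zy}$ gives
\[
\int_{|y-o|>r/3}\bar m(y)\,{\rm d}y\le Cw\Big(\bc\int_{|x|>r/6}j+f(r/6)\Big)\le Cwv^{-s\eps}.
\]
Once $v$ exceeds a constant, every pair $(x,y)$ in \eqref{Rflow} is covered by one of these two estimates. Since $w\le\bar R$, we get $\bar R'\le Cv^{-\eps''}\bar R$ on $[v_0,v_1]$, with $\eps''>0$. Hence $\bar R\le Cw$ at $v_1$.

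{\bf Step 3: linear growth afterwards.} We have $(\log\bc)'\ge\theta st\bc-Cv^{-1/3}$. So by \eqref{Rflow}, $\bar R/\bc$ grows by at most a constant factor after $v_1$. Since $v_1\le w^2\le a^K$, \eqref{crit} gives $\bc^a_{v_1}\asymp v_1^s$. Thus $\bar R/\bc\le Cwv_1^{-s}$, which is at most $Cw^\kappa$ for small $\eps$.
\end{proof}

\subsection{Lower bounds on the magnetization and the charge}

\begin{proposition}[Linear response]\label{prop-lin}
Assume that $Q(w)\le Cw^\kappa$, and let $b>\mathfrak b(\kappa)$. There is $\eps>0$ such that, for large $v$ and $h=v^{-s(1+b)}$,
\begin{equation}\label{lin}
\cM_v(h)\ge h\bc_v(1-Cv^{-\eps}),\qquad M(\beta_*,h)\ge cv^{-sb}.
\end{equation}
\end{proposition}

\begin{proof}
For $\eps\in(0,s)$, define $a$ by $a^{T-2\kappa}=v^{s+\eps}$. Then $a^K\le v$ by \eqref{small}. By \eqref{crit} and \eqref{shift}, $\bc^a_v\ge\bc_v(1-Cv^{-\eps})$. In $G^a_v$, Proposition~\ref{prop-flow}(b) gives
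\begin{equation}\label{Vb}
\bar V\le C\bc^4a^{(4\kappa-T)_+}\log a .
\end{equation}
Since $1+(4\kappa-T)_+/(T-2\kappa)=2\mathfrak b(\kappa)$, we obtain
\[
h^2\bar V/\bc\le Cv^{-2s(b-\mathfrak b(\kappa))+C\eps}\le Cv^{-\eps}
\]
for small $\eps$. By \eqref{LY} and \eqref{UV}, $\cM_v(h)\ge\cM^a_v(h)\ge h\bc-h^3\bar V/2$. This is the first claim. For the second, apply \eqref{LY} with unit weights. The fourth cumulant is then smaller in absolute value, and the susceptibility is at least $c\bc$ by Lemma~\ref{lem-diff}.
\end{proof}

\begin{proposition}[Lower bound on the charge]\label{prop-low}
If \eqref{lin} holds for $b$, then $Q(w)\ge cw^{k(b)}$.
\end{proposition}

\begin{proof}
Let $o$ have a large weight $w$. We follow $\bar R\ge w$ in $G_v+o$ from $v_1=w^{1/(1-sb)}$ to $w^K$. The edges at $o$ are added like all others, and new vertices only increase $\bar R$.

Let $h=v^{-s(1+b)}\ge1/L$. Let $n_y$ be the magnetization of $y$ in $G_v$, without $o$, in the field $(hW_x)_x$. Put $c_y=\la S;\sigma_y\ra^{\{o\}}$. Adding this field to the state with $o$ pinned raises the magnetization of $y$ to at least $n_y$. By concavity,
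\[
c_y\ge(n_y-m_y)/h .
\]

In \eqref{edge} we have $\la S;\sigma_x\sigma_y\ra=m_xc_y+m_yc_x+U_3(S,\sigma_x,\sigma_y)$. Also $\la\sigma_x\sigma_y\ra\le m_y+g_{xy}$, where $g_{oy}:=0$. Since $n_y\le1$,
\[
\frac{\pi_{xy}m_xc_y}{1+\theta\la\sigma_x\sigma_y\ra}\ge\frac{m_x}h\big(n_y-2m_y-g_{xy}-p_{xy}-\one_{\{x\sim y\}}\big).
\]
We multiply by $W_xW_y$, sum over $x\ne y$ with $y\ne o$ and $\vol(x-y)\le v$, and take expectations.
\begin{itemize}
\item Both $m_x$ and $n_y$ increase with the graph. By the Mecke formula and Harris' inequality, $m_xn_y$ contributes at least $\bar R\,v\,\cM_v(h)$.
\item The term $m_xm_y$ contributes at most $\E R^2\le2\bar R^2$, since $\Var R\le Cw^{2-7\zeta}$ by Lemma~\ref{lem-vertex} and Proposition~\ref{prop-flow}.
\item The last three terms contribute at most $Cw^2$ for $x=o$, and at most $CwL^n$ for $x\ne o$, by \eqref{star}.
\end{itemize}

It remains to bound the third cumulant. By \eqref{cl},
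\[
|U_3(S,S,S)|=2\sum_{x,y}W_xW_y\sum_A\mu^x(A)\big(m_y-m_y(G\sm A)\big).
\]
Splitting the paths from $y$ to $o$ at their first visit to $A$ gives $m_y-m_y(G\sm A)\le\sum_{u\in A}g_{yu}m_u$. We bound $\mu^x(A)$ by its value without $o$, and obtain $|U_3(S,S,S)|\le2\sum_{u\ne o}\chi_u^3m_u$. By \eqref{star}, this has mean at most $CwL^n$. Altogether,
\[
\frac{\bar R'}{\bar R}\ge\frac{\theta st}h\Big(\cM_v(h)-\frac{C\bar R}v\Big)-Cv^{-1/3}.
\]
Also $(\log\bc)'\le\theta st\bc+CL^{-9\zeta}$. By \eqref{lin} and \eqref{crit}, $q=\bar R/\bc$ therefore satisfies
\[
(\log q)'\ge-Cv^{-\eps}-Cq\,v^{s+sb-1}.
\]
At $v_1$ we have $q\ge q_1:=w/\bc_{v_1}\asymp w^{k(b)}$. On any interval where $q\le q_1$, the integral of the right-hand side is at least $-C$, because $q_1v_1^{s+sb-1}\asymp1$. Hence $Q(w)\ge cq_1$.
\end{proof}

\subsection{Upper bound on the magnetization}

\begin{proposition}[Saturation of hubs]\label{prop-sat}
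Assume the conclusion of Proposition~\ref{prop-up} for $\kappa$, and that $Q(w)\ge cw^{\kappa'}$, where $1-2s\le\kappa'\le\kappa$. Then $(H_b)$ holds with $b=(2\kappa'-\kappa)/(T-2\kappa')$.
\end{proposition}

\begin{proof}
Let $a$ be large and $v\ge a^K$. By \eqref{shift}, $\bc^a_v\le Ca^{T-2\kappa'}$. Pin all vertices of $G_v$ with weight above $a$. By subadditivity and the Mecke formula,
\[
\cM_v(h)\le h\bc^a_v+\int_a^\infty\bar R(w)\,\frac{T\,{\rm d}w}{w^{T+1}},
\]
where $\bar R(w)$ refers to a vertex of weight $w$ planted in $G^a_v$. Use Proposition~\ref{prop-up} for $w\le a^2$, and \eqref{first} for $w>a^2$. This gives $\cM_v(h)\le Ca^{T-2\kappa'}(h+a^{\kappa-T})$. Choose $a$ with $h=a^{\kappa-T}$, and let $v\to\infty$ in \eqref{approx}.
\end{proof}

\section{Quenched critical exponents: proof of Theorem~\ref{main}}\label{sec-proof}

We first compute the exponents relative to $\beta_*$. The equality $\beta_*=\beta_c$ follows in Section~\ref{sec-beta}.

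\subsection{Critical isotherm: the exponent $\bd$}

\begin{proposition}[Self-consistency]\label{prop-fix}
Let $b_0=\sup\{b\le\bar b\colon(H_b)\text{ holds}\}$. Then $b_0=\mathfrak b(k(b_0))$, and $M(\beta_*,B)=B^{b_0/(1+b_0)+o(1)}$.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop-mf}, $b_0\ge1/2$. Put $\kappa=k(b_0)$, $b_1=\mathfrak b(\kappa)<\bar b$ and $\kappa'=k(b_1)$. We apply the results of Section~\ref{sec-charge} with exponents arbitrarily close to these.

Propositions~\ref{prop-up} and \ref{prop-lin} give \eqref{lin} for all $b>b_1$. Hence $M(\beta_*,B)\ge B^{b_1/(1+b_1)+o(1)}$, which forces $b_0\le b_1$ and $\kappa'\le\kappa$. Propositions~\ref{prop-low} and \ref{prop-sat} then give
\[
b_0\ge\max\Big\{\frac12,\frac{2\kappa'-\kappa}{T-2\kappa'}\Big\}\ge b_1-C_\zeta(\kappa-\kappa'),
\]
where $C_\zeta$ depends only on $\zeta$. By \eqref{k},
\[
\kappa-\kappa'=\frac{s^2(b_1-b_0)}{(1-sb_0)(1-sb_1)}\le4s^2(b_1-b_0).
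\]
If $4C_\zeta s^2<1$, then $b_1=b_0$. Both claims follow.
\end{proof}

The map $b\mapsto\mathfrak b(k(b))$ is non-increasing on $(0,\bar b]$, so $b_0$ is its only fixed point there. It equals $1/2$ exactly when $4k(1/2)\le T$, that is, when $\tau\ge\tau_s$. Otherwise $T=(2+1/b_0)k(b_0)$, which is \eqref{quad}; the other root is of order $1/s$. So $b_0$ is the value claimed for $\bb$, and $\bd=1+1/b_0$.

\subsection{Spontaneous magnetization: the exponent $\bb$}\label{sec-beta}

\begin{lemma}[Ordering]\label{lem-order}
Let $v\ge a^K$ be large. Suppose that $\cM^a_v(\theta t(v)m/4)\ge m$ for some $m\in[1/L,1]$. Then $\cM^a_u(\theta t(u)m/4)\ge m/2$ for all $u\in[v,\sqrt N]$.
\end{lemma}

\begin{proof}
No vertices are added after $v$. At scale $u$ we use the field $h=\theta t(u)m/4$, for which $1/h\le CL(u)^2$. By \eqref{edge},
\[
\Delta_{xy}\la S\ra\ge\tfrac\theta2\big(\la\sigma_x\ra\la S;\sigma_y\ra+\la\sigma_y\ra\la S;\sigma_x\ra+U_3(S,\sigma_x,\sigma_y)\big).
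\]
By \eqref{LY}, the cumulants contribute at most $C/(uh^2)$ to \eqref{gen}. Next, $H_x=\la S;\sigma_x\ra\le1/h$ is tame, and deleting $z$ lowers $\la S\ra$ by at most $W_z+\beta\deg(z)/h$. So the proof of Lemma~\ref{lem-dec} applies to $F_y=\la\sigma_y\ra$, with no need for admissibility. Thus $y(u)=\cM^a_u(\theta t(u)m/4)$ satisfies
\[
y'\ge\tfrac12\theta st\,(y-m/2)\,\partial_h\cM-Cu^{-1/3}.
\]
The error integrates to $Cv^{-1/3}<m/2$, so $y$ never reaches $m/2$.
\end{proof}

\begin{proposition}[Value of $\bb$]\label{prop-beta}
Let $\beta=\beta_*+\delta$ with $\delta>0$ small. For every $b<b_0$ we have $M(\beta,B)\le C(\delta^b+B^{b/(1+b)})$. For every $b>b_0$ we have $M(\beta,0^+)\ge c\delta^b$.
\end{proposition}

\begin{proof}
{\bf Upper bound.} On the full graph with $N$ finite, let $m=\cM(\beta,B)$ and $y(u)=\cM(\beta-u,B+Cum)$. By \eqref{burg}, ${\rm d}y/{\rm d}u\ge C(m-y)\partial_h\cM$, so $y\ge m$. Letting $N\to\infty$ and using $(H_b)$, we find that $m=\cM_\infty(\beta,B)$ satisfies $m\le C(B+\delta m)^{b/(1+b)}$. This is the claimed bound.

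{\bf Lower bound.} We may assume that $b<\bar b$. Choose $\kappa>k(b_0)$ with $\mathfrak b(\kappa)<b$. Define $a$ by $a^{2\kappa-T}=c_1\delta$, with $c_1$ small. We follow $G^a_v$ at $\beta$, and write $\theta_*=\tanh\beta_*$.

By \eqref{lip} and \eqref{crit}, $1/\bc^a_v\ge\theta_*t(v)/2-C\delta$. So $v$ is admissible as long as $t(v)\ge C\delta$. By \eqref{small}, this includes $v=a^K$.

A scale that is admissible at $\beta$ is also admissible at smaller inverse temperatures. For admissible $v\ge a^K$, Proposition~\ref{prop-flow}(c), Proposition~\ref{prop-up} and \eqref{shift} therefore give
\[
0<1/\bc^a_v\le\theta_*t(v)+Cc_1\delta-c\delta .
\]
For small $c_1$ this forces $t(v)\ge c\delta$. Hence there is a last admissible scale $v$, and at this scale
\[
\theta t(v)\bc=10,\qquad t(v)\asymp\delta .
\]

Up to this scale $\bc\le C/\delta$. So by \eqref{lip}, $\bar R$ changes by a bounded factor between $\beta_*$ and $\beta$. Thus $Q(w)\le Cw^\kappa$ for $w\le a$ also at $\beta$, and \eqref{Vb} holds. For $h\asymp\delta^{1+b}$ we get
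\[
h^2\bar V/\bc\le C\delta^{2(b-\mathfrak b(\kappa))}\log(1/\delta)\le1 ,
\]
and hence $\cM^a_v(h)\ge h\bc/2=5h/(\theta t(v))$. Lemma~\ref{lem-order} now applies with $m=\delta^b$.

Given $B>0$, choose a fixed $u$ so large that $t(u)<c\delta$ and $a\theta t(u)m/4\le B$. All weights in $G^a_u$ are at most $a$, so the uniform field $B$ dominates the weighted field of Lemma~\ref{lem-order}. The last claim of Lemma~\ref{lem-diff} then gives $M(\beta,B)\ge c\delta^b$, with $c$ independent of $B$.
\end{proof}

By Proposition~\ref{prop-fix}, $M(\beta_*,0^+)=0$. By Proposition~\ref{prop-beta}, $M(\beta,0^+)>0$ for $\beta>\beta_*$. Therefore $\beta_c=\beta_*$ and $\bb=b_0$.

\begin{proof}[Proof of Corollary~\ref{joint}]
The upper bound is in Proposition~\ref{prop-beta}. For the lower bound, use $M(\beta,B)\ge\max\{M(\beta,0^+),M(\beta_c,B)\}$.
\end{proof}

\subsection{Susceptibility: the exponent $\bg$}

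\begin{proposition}[Value of $\bg$]
As $\beta\nearrow\beta_c$, $\chi(\beta,0^+)\asymp(\beta_c-\beta)^{-1}$.
\end{proposition}

\begin{proof}
Let $\beta=\beta_c-\delta$. Every fixed $v$ is admissible on $[\beta,\beta_c]$. By Proposition~\ref{prop-flow}(c), \eqref{lip} and \eqref{crit}, for $v^s\ge2$,
\[
c\delta\le1/\bc_v\le C(t(v)+\delta).
\]
Since $\cM_v(B)\le B\bc_v$, \eqref{approx} gives $M(\beta,B)\le CB/\delta$. Conversely, as in the proof of Proposition~\ref{prop-lin}, the unweighted magnetization of $G_v$ is at least $cB\bc_v-B^3\bar V/2$, where $\bar V$ is bounded uniformly in $N$. Let $N\to\infty$, then $B\searrow0$, and then $v\to\infty$. This gives $\chi(\beta,0^+)\ge c/\delta$.
\end{proof}

This completes the proof of Theorem~\ref{main}. \qed

\begin{table}[ht]
\caption{Main notation}\label{symbols}
\medskip\centering
\begin{tabular}{l|l|l}
\textbf{Symbol}&\textbf{Definition}&\textbf{Description}\\ \hline
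$T$&$(\tau-1)/(1+s)$&Tail exponent of the weights\\
$\theta$&$\tanh\beta$&High-temperature edge weight\\
$L$, $\ell$&$v^{1/K}$, $\min\{a,L\}$&Weight cut-offs at scale $v$\\
$t(v)$&$t_0v^{-s}$&Intensity of the edges beyond scale $v$\\
$G^a_v$&&Cut-off graph\\
$\av H$&$N^{-1}\E\sum_xW_xH_x$&Weighted quenched average\\
$\bc$, $X$&$\av\chi$, $\av{\chi^2}$&Susceptibility and its second moment\\
$\bar V$&$\av V$&Weight of intersecting backbones\\
$\cM$&$N^{-1}\E\la S\ra$&Weighted magnetization\\
$R_A$&$\la S\ra^A$&Response to a pinned set\\
$Q(w)$&$\bar R/\bc$ at scale $w^K$&Charge of a hub\\
$k$, $\mathfrak b$&\eqref{k}, \eqref{bk}&Exponent maps\\ \hline
\end{tabular}
\end{table}

\end{document}
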